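\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qt}[thm]{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathrm H}
\newcommand{\tX}{\tilde X}

\title[Aspherical K\"ahler surfaces]{Meromorphic convexity of the universal covering of aspherical K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler surface whose universal covering $\tX$ is contractible. We prove that $\tX$ becomes Stein after removal of a closed complex curve, which can be chosen to avoid any given compact set. Moreover $\tX$ is convex with respect to its meromorphic functions, and complex curves with boundary in a fixed compact set cannot escape to infinity.

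This establishes a meromorphic form of the Shafarevich conjecture for all aspherical K\"ahler surfaces, with no assumption on the linear representations of the fundamental group.
\end{abstract}

\maketitle

\section*{Introduction}

The Shafarevich conjecture on the holomorphic convexity of universal coverings has the following special case, singled out in \cite[Conj.~6.4]{LMW} for projective manifolds.

\begin{qt}\label{question}
Is the universal covering of an aspherical\footnote{A connected manifold is \emph{aspherical} if its universal covering is contractible.} compact K\"ahler manifold a Stein manifold?
\end{qt}

In dimension two we obtain the following answer, in which poles are allowed, but only arbitrarily far away.

\begin{thm}\label{main}
Let $\tX$ be the universal covering of an aspherical compact K\"ahler surface, and let $K\subset\tX$ be compact.
\begin{enumerate}
\item There is a closed analytic curve $D\subset\tX$, possibly empty, such that $D\cap K=\emptyset$ and $\tX\setminus D$ is Stein.
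\item For every $x$ outside some compact set, there is a meromorphic function $f$ on $\tX$, holomorphic near $K\cup\{x\}$, with $|f(x)|>\sup_K|f|$.
\item The closed analytic curves of $\tX\setminus K$ which are relatively compact in $\tX$ are all contained in a single compact subset of $\tX$.
\end{enumerate}
\end{thm}

Much of what is known about K\"ahler groups and their coverings was obtained through linear representations. Linear K\"ahler groups were shown in \cite{CCE14} to be virtually projective, and the corresponding universal coverings are holomorphically convex (\cite{KR}, \cite{EKPR}, \cite{CCE15}). In the first statement linearity has turned out to be superfluous: all K\"ahler groups are projective \cite{JL}. In the second it cannot be dropped. There is a projective surface whose universal covering is not holomorphically convex \cite{Oa}, and a projective fourfold whose universal covering is not Stein although it has no compact subvariety of positive dimension \cite{Ob}. Question \ref{question} asks whether a purely homotopical hypothesis can replace linearity.

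We do not settle this question in full: the conclusions of Theorem \ref{main} would all follow from $\tX$ being Stein, and we do not prove the converse (see Question \ref{final}). To our knowledge they were not known for arbitrary fundamental group\footnote{Every covering of a projective manifold is convex with respect to the sections of a sufficiently positive line bundle \cite{N}, and the complement of the preimage of an ample divisor is Stein. This preimage meets every fundamental domain, however. The point in (1) and (2) is to keep the poles away from $K$.}. Assertion (3) contains the discrete disc property, studied in \cite{CJ} as a weak form of holomorphic convexity for coverings; it can fail for increasing unions of Stein manifolds \cite{F}.

\medskip

The proof has two parts. Surfaces of Euler characteristic zero are covered by classification. For the others, $\pi_1(X)$ has a non-zero $\ell^2$-Betti number. We show that this forces product sets in the group to grow (Proposition \ref{growth}), and we confront this growth with a Monge--Amp\`ere volume estimate. The outcome, valid in every dimension, is a negative plurisubharmonic function on $\tX$ which tends to zero in the mean at infinity (Theorem \ref{psh}).

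The sublevel sets of this function may be unbounded, but they become thin at infinity. On a surface they can then be cut across by small holomorphic discs. Removing these discs gives Stein domains (Proposition \ref{exhaustion}). Intersecting curves with them gives (3) (Proposition \ref{curves}). Approximating them by global divisors gives a Runge theorem for meromorphic functions on $\tX$ (Theorem \ref{runge}), from which (1) and (2) follow.

\section{A plurisubharmonic function vanishing at infinity}

Our basic tool converts a numerical invariant of the deck group into a plurisubharmonic (psh) function.

\begin{thm}\label{psh}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and $\tX\to X$ a connected Galois covering with infinite group $\Gamma$. Assume that $\Gamma$ has a finite classifying space and that $b_k^{(2)}(\Gamma)>0$ for some $k$. Then there is a psh function $u:\tX\to[-1,0)$ such that $u\circ\gamma\to0$ in $L^1_{\rm loc}(\tX)$ as $\gamma$ leaves the finite subsets of $\Gamma$.
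\end{thm}

We use \cite{L} for $\ell^2$-Betti numbers and \cite{GZ} for Bedford--Taylor theory.

\medskip

The example of complex tori shows that some hypothesis on $\Gamma$ is needed. Note also that only convergence in the mean is asserted: $u$ is constant along every entire curve of $\tX$. The volume estimate in the proof is a pluripotential counterpart of the Siegel-type counts of $L^2$ sections in \cite{NR}.

\begin{proof}[Proof of Theorem \ref{psh}]
Fix a relatively compact open set $U\subset\tX$ with $\Gamma U=\tX$. For $M\geq1$ put
$$\varphi_M=\sup\{\varphi\ :\ \varphi \text{ is $\omega$-psh on }\tX,\ \varphi\leq0,\ \varphi\leq-M\text{ on }U\}.$$
Since $U$ is open, the upper regularization of $\varphi_M$ is a competitor. Thus $\varphi_M$ is $\omega$-psh, with values in $[-M,0]$, and equals $-M$ on $U$.

This function has compact support. Indeed, the word length and an equivariant partition of unity give a smooth exhaustion $\rho\geq0$ of $\tX$ with bounded first and second derivatives. If $\chi:\RR\to[0,1]$ is smooth, compactly supported and equal to $1$ near $0$, then $-M\chi(\rho/R)$ is a competitor for $R$ large.

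By balayage on small balls, the measure $\mu=(\omega+dd^c\varphi_M)^n$ vanishes on the open set $\{\varphi_M<0\}\setminus\overline U$. Let $\mu'$ be the Monge--Amp\`ere measure of $\max(\varphi_M,-1/2)$. The measures $\mu$ and $\mu'$ agree on $\{\varphi_M>-1/2\}$. By Stokes' formula they have the same mass on a relatively compact neighbourhood of the support of $\varphi_M$, hence on $\{\varphi_M\leq-1/2\}$. As $\mu'=\omega^n$ on the open set $\{\varphi_M<-1/2\}$, the Chern--Levine--Nirenberg inequality gives
$$\int_{\{\varphi_M<-1/2\}}\omega^n\leq\mu(\overline U)\leq CM^n,$$
with $C$ independent of $M$. The translates of $U$ overlap boundedly, so the sets
$$B_M=\{\gamma\in\Gamma\ :\ \varphi_M\leq-1\text{ on }\gamma U\}$$
satisfy
\begin{equation}\label{poly}
1\leq|B_M|\leq C'M^n.
\end{equation}

For $M'\geq M$, the function $(M/M')\varphi_{M'}$ is a competitor for $\varphi_M$. Hence $\varphi_M/M$ decreases, as $M\to\infty$, to a psh function $u$ with values in $[-1,0]$. We have $u=-1$ on $U$, so $u<0$ everywhere by the maximum principle. For $0<c<1$ let
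$$S_c=\{\gamma\in\Gamma\ :\ u<-c\text{ on }\gamma\overline U\}.$$
By upper semicontinuity, these sets increase to $\Gamma$ as $c\to0$. If $\gamma\in S_c$, the increasing open sets $\{\varphi_M/M<-c\}$ cover $\gamma\overline U$. For $M$ large, $\varphi_M\circ\gamma$ is therefore a competitor for $\varphi_{cM}$. So $\varphi_M\circ\gamma\leq\varphi_{cM}$, and
\begin{equation}\label{translate}
\gamma B_{cM}\subset B_M\qquad(\gamma\in S_c,\ M\text{ large}).
\end{equation}

We claim that $S_c$ is finite. Let $\Sigma\subset\Gamma$ be the finite set given by Proposition \ref{growth} below. Choose $c_0$ with $\Sigma\subset S_{c_0}$, and put $t=cc_0$. If $A\subset S_c$ is finite, \eqref{translate} gives $A\Sigma B_{tM}\subset B_M$ for all large $M$. By \eqref{poly}, there are arbitrarily large $M$ with $|B_M|\leq2t^{-n}|B_{tM}|$. The proposition, applied with $B=B_{tM}$, then bounds $|A|$ in terms of $c$ alone. This proves the claim.

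It follows that $\max_{\overline U}u\circ\gamma\to0$ as $\gamma\to\infty$. The family $(u\circ\gamma)$ is relatively compact in $L^1_{\rm loc}$. By Hartogs' lemma, each of its limits as $\gamma\to\infty$ is a non-positive psh function vanishing at a point of $\overline U$, hence is zero.
\end{proof}

It remains to prove the group-theoretic statement. The dimension argument follows Cheeger--Gromov \cite{CG} and Gaboriau \cite{G}, and the random map is Broder's min-wise hashing \cite{Bd}. Sparse random nets are used for related purposes in \cite{Sl}.

\begin{prop}\label{growth}
Let $\Gamma$ be a group with a finite classifying space and $b=b_k^{(2)}(\Gamma)>0$. There are a finite set $\Sigma\subset\Gamma$ and a constant $C$ such that, for all non-empty finite subsets $A,B$ of $\Gamma$,
$$|A|\leq C\left(\frac{|A\Sigma B|}{|B|}\right)^{k+1}.$$
\end{prop}

\begin{proof}
Let $Y$ be a finite aspherical simplicial complex with fundamental group $\Gamma$, and order its vertices. Let $C_*$ be the complex of finite real chains of $\tilde Y$, and $E_*=\RR[\Gamma^{*+1}]$ the homogeneous bar complex. An equivariant map from the vertices of $\tilde Y$ to $\Gamma$ assigns to each $j$-simplex $\sigma$ an element $\iota\sigma\in\Gamma^{j+1}$, and so defines a chain map $\iota:C_*\to E_*$. Both complexes are free resolutions of $\RR$. Hence there are an equivariant chain map $r:E_*\to C_*$ and an equivariant $h$ with $r\iota-\mathrm{id}=\partial h+h\partial$. Let $\sigma_1,\dots,\sigma_d$ represent the orbits of $k$-simplices, and let $\Sigma$ be the set of entries of the tuples $\iota\sigma_i$.

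Consider any map $p:\Gamma\to\Gamma$ such that $p(g)\in gB$ for all $g$. Acting on each entry, it gives a chain map $p_*$ of $E_*$, homotopic to the identity through
$$P(g_0,\dots,g_j)=\sum_i(-1)^i(g_0,\dots,g_i,p(g_i),\dots,p(g_j)).$$
The map $F=rp_*\iota$ thus satisfies $F-\mathrm{id}=\partial H+H\partial$, where $H=h+rP\iota$. For a given simplex $\sigma$, the chains $\gamma^{-1}F(\gamma\sigma)$ and $\gamma^{-1}H(\gamma\sigma)$ range over a finite set as $\gamma$ and $p$ vary. So $F$ and $H$ extend to $\ell^2$-chains, with norms bounded independently of $p$. If $\Pi$ is the orthogonal projection onto the harmonic $\ell^2$-chains of degree $k$, we get $\Pi F\Pi=\Pi$.

Call two $k$-simplices equivalent if they have the same image under $p_*\iota$. The classes $[\sigma]$ are finite. Let $Q$ be the orthogonal projection given by averaging over each class. Then $F=FQ$ in degree $k$, and so
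\begin{equation}\label{factor}
\Pi=\Pi FQ\Pi.
\end{equation}

Now attach to the elements of $\Gamma$ independent labels, uniform in $[0,1]$, and let $p(g)$ be the element of $gB$ with the smallest label. This rule is equivariant. Therefore $F$, $Q$ and $\Pi$ belong to the von Neumann algebra of bounded measurable equivariant families of operators on $\ell^2$-chains of degree $k$, which carries the finite trace $\tau(T)=\sum_i\EE\langle T\sigma_i,\sigma_i\rangle$. By \eqref{factor}, the operator $Q\Pi$ has right support $\Pi$, and its left support is at most $Q$. These two supports have the same trace, whence
\begin{equation}\label{trace}
b=\tau(\Pi)\leq\tau(Q)=\sum_{i=1}^d\EE\frac1{|[\sigma_i]|}.
\end{equation}

Fix $\sigma=\sigma_i$ and write $\iota\sigma=(s_0,\dots,s_k)$. Let $\nu$ be the number of distinct tuples $(p(as_0),\dots,p(as_k))$ with $a\in A$. The simplices $a\sigma$ are distinct and lie in $\nu$ classes, so by invariance
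$$\EE\frac1{|[\sigma]|}=\frac1{|A|}\,\EE\sum_{a\in A}\frac1{|[a\sigma]|}\leq\frac{\EE\nu}{|A|}.$$
Put $L=|A\Sigma B|/|B|\geq1$. For an integer $m\geq1$, let $J$ consist of the $m$ elements of $A\Sigma B$ with the smallest labels (all of them if there are fewer than $m$). The subset $as_jB$ misses $J$ with probability at most $(1-1/L)^m\leq e^{-m/L}$. If it meets $J$, then $p(as_j)\in J$. Consequently $\EE\nu\leq m^{k+1}+(k+1)|A|e^{-m/L}$, and \eqref{trace} yields
$$b\leq\frac{d\,m^{k+1}}{|A|}+d(k+1)e^{-m/L}.$$
Choose $\lambda\geq1$ with $d(k+1)e^{-\lambda}\leq b/2$, and take $m=\lceil\lambda L\rceil$. We obtain $|A|\leq(2d/b)(2\lambda L)^{k+1}$.
\end{proof}

\section{Application to aspherical surfaces}

From now on $(X,\omega)$ is an aspherical compact K\"ahler surface, $\tX$ is its universal covering, and $\Gamma=\pi_1(X)$. The form $\omega$ is exact on $\tX$. Hence $\tX$ contains no compact curve, and $X$ contains no rational curve.

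Suppose that the topological Euler characteristic $e(X)$ is zero. By the Enriques--Kodaira classification \cite{BHPV}, $X$ is a torus, a bielliptic surface, or a properly elliptic surface whose fibres all have smooth reduction. Then $\tX$ is $\CC^2$ or the product of $\CC$ with a disc \cite{W}. It is Stein, and Theorem \ref{main} is immediate.

We may therefore assume, throughout this section, that $e(X)\neq0$. Since $e(X)=\sum(-1)^kb_k^{(2)}(\Gamma)$, Theorem \ref{psh} applies. We fix the function $u$ that it provides.

\begin{defi}\label{def}
A \emph{sublevel set} is an open set $N=\{u<-c\}$ with $0<c<1$. A \emph{cutting disc} for $N$ at a point $x$ is a holomorphically embedded closed disc $\Delta\subset\tX$ of diameter at most $1$, containing $x$ in its interior, such that $\partial\Delta\cap N=\emptyset$.
\end{defi}

Every compact subset of $\tX$ lies in a sublevel set. If $\Delta$ is a cutting disc, then $\Delta\cap N$ is a \emph{closed} analytic curve of $N$, possibly empty, and thus a divisor.

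\begin{lem}\label{discs}
A sublevel set has a cutting disc at every point outside some compact subset of $\tX$.
\end{lem}

\begin{proof}
We recall the classical minimum modulus estimate. Let $v\leq0$ be subharmonic on the unit disc, with $v(y)\geq-\eta$ for some $|y|\leq1/2$. Then $v\geq-C\eta$ on some circle $|z|=r$ with $1/4\leq r\leq1/2$, where $C$ is an absolute constant.

To see this, use the Riesz representation to write $-v=h+\int G(\cdot,\zeta)\,d\mu(\zeta)$. Here $G$ is the Green function of the disc, $\mu$ is the part of the Riesz measure in $\{|\zeta|\leq3/4\}$, and $h$ is non-negative and harmonic on $\{|z|<3/4\}$. Evaluating at $y$ and using Harnack's inequality, we find that the mass of $\mu$ and $\sup_{|z|\leq1/2}h$ are $O(\eta)$. For $|z|=r$ we have $G(z,\zeta)\leq\log\big(2/\big|r-|\zeta|\big|\big)$. The integral of this bound over $r\in[1/4,1/2]$ is bounded uniformly in $\zeta$, and the estimate follows.

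As $X$ is compact, every $x\in\tX$ is the centre of a coordinate unit ball of diameter at most $1$ whose half ball contains a metric ball about $x$ of fixed radius. By Theorem \ref{psh}, if $x$ is far enough away, the half ball contains a point $y\neq x$ with $u(y)\geq-c/C$. Apply the estimate to $u$ on the complex line through $x$ and $y$.
\end{proof}

\subsection{Exhaustion by Stein domains}

We first use cutting discs to discard the unbounded part of a sublevel set.

\begin{prop}\label{exhaustion}
Every compact set $K\subset\tX$ is contained in a connected, relatively compact Stein open set.
\end{prop}

\begin{proof}
We may assume $K$ connected. Let $N$ be a sublevel set containing the closed $2$-neighbourhood of $K$. Let $L$ be a compact set containing this neighbourhood, such that $N$ has a cutting disc $\Delta_x$ at each $x\notin L$. Let $\Omega$ be the interior of
$$\bigcap_{x\notin L}(N\setminus\Delta_x).$$
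It contains $K$ and is contained in $L$.

In a coordinate ball, $N$ is pseudoconvex, and so is the complement in $N$ of the divisor $\Delta_x\cap N$. The interior of an intersection of pseudoconvex open subsets of $\CC^2$ is pseudoconvex. Hence $\Omega$ is locally Stein.

By a theorem of Elencwajg \cite{E}, a relatively compact locally Stein open subset of a manifold carrying a continuous strictly psh function is Stein. Lemma \ref{strict} below provides such a function near $\overline\Omega$. We conclude by taking the component of $\Omega$ which contains $K$.
\end{proof}

The next lemma adapts a duality argument used by Lamari \cite{La} on compact surfaces.

\begin{lem}\label{strict}
Every relatively compact open set $\Omega\subset\tX$ carries a continuous strictly psh function.
\end{lem}

\begin{proof}
Choose open sets $\Omega\Subset\Omega_1\Subset\Omega_2\Subset\tX$, and a compactly supported $1$-form $\alpha$ with $d\alpha=\omega$ on $\Omega_2$. The group $\Gamma$ is infinite and has a non-zero $\ell^2$-Betti number, so it is not amenable \cite{CG}. The Laplacian on functions is then invertible on $L^2(\tX)$ \cite{Bk}. By uniform ellipticity it is an isomorphism $W^{s+2}\to W^s$ between $L^2$ Sobolev spaces, for every $s$.

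Let $T\geq0$ be a smooth $(1,1)$-form with compact support in $\Omega_2$, normalized by $\int T\wedge\omega=1$. Constants below do not depend on $T$. Solve $dd^c\varphi\wedge\omega=T\wedge\omega$, with $\varphi$ in all the spaces $W^s$. Since $W^3\subset C^0$ in real dimension $4$, the right-hand side is bounded in $W^{-3}$. Thus $\|\varphi\|_{W^{-1}}\leq C$.

The form $\theta=T-dd^c\varphi$ is primitive of type $(1,1)$, so $\int\theta\wedge\theta=-\|\theta\|^2_{L^2}$. We have $T\wedge T\geq0$, and $\int(dd^c\varphi)^2=0$ by density of test functions in $W^2$. Therefore
$$\|\theta\|^2_{L^2}\leq2\int\varphi\,dd^cT\leq C\|dd^cT\|_{W^1}.$$
On the other hand
$$1=\int T\wedge d\alpha=\int\theta\wedge d\alpha\leq C\|\theta\|_{L^2}.$$
The convex set of all such forms $dd^cT$ is thus at positive distance from $0$ in $W^1$. The Hahn--Banach theorem gives a distribution $v$ with $\langle v,dd^cT\rangle\geq1$ for all these $T$. In other words $dd^cv\geq\omega$ on $\Omega_2$, and $v$ is a psh function there.

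Demailly's approximation theorem\footnote{\cite[Prop.~3.7]{D}. It is stated for compact manifolds, but its proof glues Bergman kernels on finitely many balls and applies to any relatively compact open subset.} replaces $v$ on $\Omega_1$ by a function $\psi$ with $dd^c\psi\geq\omega/2$, which is continuous outside an analytic set $Z$ of dimension at most one and tends to $-\infty$ along $Z$. As $Z$ contains no compact curve, it is Stein. It has a Stein neighbourhood \cite{Si}, on which we choose a smooth strictly psh function $w$. For $R$ large, the function equal to $\max(\psi,w-R)$ near $Z$ and to $\psi$ elsewhere is well defined, continuous and strictly psh on $\Omega$.
\end{proof}

\subsection{Topology of the sublevel sets}

We now combine Proposition \ref{exhaustion} with the Morse theory of Runge pairs \cite{AN}. We write $\hat Q_\Omega$ for the holomorphically convex hull of a compact set $Q$ in a Stein manifold $\Omega$.

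\begin{lem}\label{morse}
Let $N$ be a sublevel set, $\Omega\subset\tX$ a Stein open set, and $Q\subset N\cap\Omega$ compact. There is a Stein open set $V$, Runge in $\Omega$, such that $\hat Q_\Omega\subset V\subset N\cap\Omega$ and:
\begin{enumerate}
\item $\HH_2(V,\ZZ)\to\HH_2(\Omega,\ZZ)$ is injective;
\item every holomorphic line bundle on $V$ extends to $\Omega$.
\end{enumerate}
In particular $\HH_2(N,\ZZ)=0$.
\end{lem}

\begin{proof}
On a Stein manifold, holomorphic and psh hulls coincide (\cite{Ho}, \cite{FN}). Thus $u\leq\max_Qu$ on $\hat Q_\Omega$, and $\hat Q_\Omega\subset N$. There is then a smooth strictly psh exhaustion $\rho$ of $\Omega$ which is negative on $\hat Q_\Omega$ and positive on $\Omega\setminus N$ \cite[Th.~5.1.6]{Ho}. After a small perturbation, $\rho$ is a Morse function with $0$ as a regular value.

The set $V=\{\rho<0\}$ is Stein and Runge in $\Omega$. The critical points of $\rho$ have index at most $2$, so $\HH_3(\Omega,V;\ZZ)$ and $\HH^3(\Omega,V;\ZZ)$ vanish. This gives (1), and also the surjectivity of $\HH^2(\Omega,\ZZ)\to\HH^2(V,\ZZ)$. The latter is (2), because line bundles on a Stein manifold are classified by $\HH^2(\cdot,\ZZ)$.

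Finally, a $2$-cycle of $N$ bounds in $\tX$, hence in some Stein open set $\Omega$ by Proposition \ref{exhaustion}. Taking for $Q$ its support, we see from (1) that it bounds in $V\subset N$.
\end{proof}

Assertion (3) of Theorem \ref{main} now comes from a linking argument, in the spirit of Alexander's work on holomorphic hulls \cite{A}.

\begin{prop}\label{curves}
Let $K\subset\tX$ be compact. The closed analytic curves of $\tX\setminus K$ which are relatively compact in $\tX$ have relatively compact union.
\end{prop}

\begin{proof}
Let $P$ be a compact semianalytic neighbourhood of $K$, and $N$ a sublevel set containing $P$. Let $Z$ be one of the curves under consideration. No irreducible component of $Z$ is compact, so the closure of each meets $K$. The maximum principle gives $u\leq\max_Ku$ on $Z$, hence $Z\subset N$. The pair $(Z\cup P,P)$ is compact and triangulable, and the complex orientation of $Z$ defines a class
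$$[Z]\in\HH_2(N,P;\ZZ).$$
By Lemma \ref{morse}, this group injects into $\HH_1(P,\ZZ)$. It therefore has finite rank.

Suppose that the proposition fails. Using Lemma \ref{discs}, choose inductively such curves $Z_i$, points $x_i\in Z_i$ at distance greater than $1$ from $P\cup Z_1\cup\dots\cup Z_{i-1}$, and cutting discs $\Delta_i$ for $N$ at $x_i$. Each $\Delta_i\cap N$ is a closed complex submanifold of $N$ disjoint from $P$. Intersection with it defines a class $\delta_i\in\HH^2(N,P;\ZZ)$.

For $j<i$ we have $Z_j\cap\Delta_i=\emptyset$. The set $Z_i\cap\Delta_i$ avoids $\partial\Delta_i$, because $Z_i\subset N$. It is thus a compact analytic subset of an open disc, hence finite, and it contains $x_i$. By positivity of intersections of complex curves,
$$\langle\delta_i,[Z_i]\rangle>0,\qquad\langle\delta_i,[Z_j]\rangle=0\quad(j<i).$$
The infinitely many classes $[Z_i]$ are then linearly independent, a contradiction.
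\end{proof}

\begin{rem}
If $S$ is a compact connected Riemann surface with boundary and $f:S\to\tX$ is a non-constant holomorphic map with $f(\partial S)\subset K$, then $f(S)\setminus K$ is a closed analytic curve of $\tX\setminus K$. So $f(S)$ lies in a compact set depending only on $K$, whatever the genus of $S$ and the area of $f$.
\end{rem}

\subsection{Meromorphic functions on the universal covering}

\begin{thm}\label{runge}
For every compact set $K\subset\tX$ there is a compact set $K'\supset K$ with the following properties.
\begin{enumerate}
\item Every function holomorphic near $K'$ is a uniform limit on $K$ of meromorphic functions on $\tX$ which are holomorphic near $K$.
\item For every $x\notin K'$ there is a meromorphic function $f$ on $\tX$, holomorphic near $K\cup\{x\}$, with $|f(x)|>\sup_K|f|$.
\end{enumerate}
\end{thm}

The second property is assertion (2) of Theorem \ref{main}. Let us first deduce from it assertion (1), the only one that remains.

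\begin{cor}\label{zariski}
Every compact set $K\subset\tX$ is disjoint from a closed analytic curve $D$, possibly empty, whose complement is Stein.
\end{cor}

\begin{proof}[Proof of Corollary \ref{zariski}]
Choose an exhaustion of $\tX$ by compact sets $K=K_0\subset K_1\subset\cdots$, with $K_j'$ contained in the interior of $K_{j+1}$. The shell $A_j=K_{j+2}\setminus\mathrm{int}\,K_{j+1}$ is compact and disjoint from $K_j'$. By rescaling and taking powers in Theorem \ref{runge}(2), we find for each $j$ finitely many meromorphic functions $f_{j,i}$ on $\tX$ such that:
\begin{itemize}
\item each $f_{j,i}$ is holomorphic near $K_j$, with $|f_{j,i}|<1$ on $K_j$;
\item near each point of $A_j$, some $f_{j,i}$ is holomorphic and $|f_{j,i}|>j$.
\end{itemize}
Their polar divisors form a locally finite family. The union $D$ of this family is a closed analytic curve disjoint from $K$.

The function $\psi=\max(1,\sup_{j,i}|f_{j,i}|)$ is locally a finite maximum, hence is continuous and psh on $\tX\setminus D$. The sets $V_t=\{\psi<t\}$ are relatively compact in $\tX$. Given $t<t'$, choose a Stein open set $\Omega\supset V_{t'}$. Then $V_t$ and $V_{t'}$ are sublevel sets of a continuous psh function on the Stein manifold $\Omega\setminus D$. They are Stein and Runge in $\Omega\setminus D$, so $V_t$ is Runge in $V_{t'}$. An increasing union of Stein manifolds, each Runge in the next, is Stein.
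\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Lemma \ref{uniform} below attaches to every compact set $Q\subset\tX$ a compact set $L\supset Q$. We denote by $Q^*$ a compact neighbourhood of $L$.

\emph{Step 1: approximation on a Stein open set.} Let $\Omega$ be a connected, relatively compact Stein open set containing $Q^*$, and let $h$ be holomorphic near $Q^*$. We claim that $h$ is a uniform limit on $Q$ of quotients $p/e$, where $p,e\in\OO(\Omega)$ and $e$ has no zero on $Q$. This is the meromorphic Oka--Weil argument (compare \cite{Hi}).

By Lemma \ref{uniform} and compactness, there are $g_1,\dots,g_r\in\OO(\Omega)$ with $|g_i|>1$ on $Q$, such that the sets $\{|g_i|<1\}$ cover $\partial Q^*$. Put $g=g_1\cdots g_r$ and $\Omega^\circ=\{g\neq0\}$. The hull of $Q$ in the Stein manifold $\Omega^\circ$ lies in $\bigcap_i\{|g_i|\geq1\}$, so it misses $\partial Q^*$. The function equal to $h$ on $Q^*$ and to $0$ elsewhere is thus holomorphic near this hull. By the Oka--Weil theorem, $h$ is a uniform limit on $Q$ of elements of $\OO(\Omega^\circ)$.

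Now $z\mapsto(z,1/g(z))$ embeds $\Omega^\circ$ as a closed submanifold of $\Omega\times\CC$. Extend an element of $\OO(\Omega^\circ)$ to $\Omega\times\CC$ and expand it in the last variable. This approximates it on $Q$ by polynomials in $1/g$ with coefficients in $\OO(\Omega)$, and proves the claim.

\emph{Step 2: passage to the limit.} What matters here is that $Q^*$ does not depend on $\Omega$. We may assume $K\neq\emptyset$. Let $K_0$ be a compact neighbourhood of $K$, and put $K'=K_0^*\cup K^*$. Complete $K_0$ to an exhaustion of $\tX$ by compact sets with $K_j\subset\mathrm{int}\,K_{j+1}$. Choose an increasing sequence of connected, relatively compact Stein open sets $\Omega_j\supset K_j^*$.

Let $h$ be holomorphic near $K'$. By Step 1 there are $p_0,q_0\in\OO(\Omega_0)$ such that, on $K_0$, the function $q_0$ has no zero and $p_0/q_0$ is as close to $h$ as we wish. Given $p_j,q_j\in\OO(\Omega_j)$ and $\varepsilon_j>0$, apply Step 1 to both functions and take a common denominator. We get $p_{j+1},q_{j+1},e_{j+1}\in\OO(\Omega_{j+1})$ such that, on $K_j$, the function $e_{j+1}$ has no zero and
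$$\left|\frac{p_{j+1}}{e_{j+1}}-p_j\right|+\left|\frac{q_{j+1}}{e_{j+1}}-q_j\right|<\varepsilon_j.$$
Fix $\varepsilon>0$, and at each stage choose $\varepsilon_j\leq\varepsilon2^{-j}\min_{K_i}|e_{i+1}\cdots e_j|$ for all $i\leq j$. For every $i$, the limits
$$P_i=\lim_{j\to\infty}\frac{p_j}{e_{i+1}\cdots e_j},\qquad Q_i=\lim_{j\to\infty}\frac{q_j}{e_{i+1}\cdots e_j}$$
then exist uniformly on $K_i$. They are holomorphic on its interior, and satisfy $P_{i+1}=e_{i+1}P_i$ and $Q_{i+1}=e_{i+1}Q_i$ on $K_i$.

On $K_0$, the functions $P_0$ and $Q_0$ are within $2\varepsilon$ of $p_0$ and $q_0$. For small $\varepsilon$, therefore, $Q_0$ has no zero on $K_0$. The set of points at which the germs of the $Q_i$ vanish is open and closed in $\tX$, hence empty. The quotients $P_i/Q_i$ thus glue to a meromorphic function on $\tX$. It is holomorphic near $K$ and close to $h$ on $K$. This proves (1).

\emph{Step 3: separation.} Let $x\notin K'$, and let $\Omega$ be a relatively compact Stein open set containing $(K\cup\{x\})'$. Lemma \ref{uniform} gives $g\in\OO(\Omega)$ which vanishes at $x$ and nowhere on $K$. Apply (1) to $K\cup\{x\}$ to approximate $g$ by a meromorphic function $F$ on $\tX$, holomorphic near $K\cup\{x\}$, so closely that $F-F(x)$ has no zero on $K$. For small $\delta>0$, the function $f=1/(F-F(x)+\delta)$ satisfies (2).
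\end{proof}

The proof relied on the following uniform statement.

\begin{lem}\label{uniform}
For every compact set $Q\subset\tX$ there is a compact set $L\supset Q$ with the following property. If $\Omega$ is any relatively compact Stein open set containing $Q$, and $x\in\Omega\setminus L$, then some $g\in\OO(\Omega)$ vanishes at $x$ and nowhere on $Q$.
\end{lem}

\begin{proof}
Let $N$ be a sublevel set containing $Q$. Take $L$ containing the closed $1$-neighbourhood of $Q$, and large enough for $N$ to have a cutting disc at every point outside $L$.

Let $\Omega$ and $x$ be as in the statement. Since $\tX$ is contractible, Proposition \ref{exhaustion} gives a Stein open set $\Omega^+\supset\Omega$ such that the inclusion $\Omega\to\Omega^+$ is null-homotopic. Write $\hat Q$ for the hull of $Q$ in $\Omega^+$. If $x\notin\hat Q$, there is $f\in\OO(\Omega^+)$ with $|f(x)|>\sup_Q|f|$, and $g=f-f(x)$ will do.

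Suppose that $x\in\hat Q$. Let $V$ be given by Lemma \ref{morse} for $Q\subset N\cap\Omega^+$, and let $\Delta$ be a cutting disc for $N$ at $x$. Then $\Delta\cap V$ is a divisor of $V$ which passes through $x$ and misses $Q$. Its line bundle extends to a line bundle $\mathcal L$ on $\Omega^+$.

As $V$ is Runge in $\Omega^+$, the section $s$ defining the divisor is a uniform limit on $\hat Q$ of sections $s_m\in\HH^0(\Omega^+,\mathcal L)$. Fix a global section $s_*$ with $s_*(x)\neq0$. Since $s_m(x)\to0$, the section $s_m-(s_m(x)/s_*(x))s_*$ vanishes at $x$ and, for $m$ large, nowhere on $Q$. Finally $\mathcal L|_\Omega$ is topologically trivial, hence holomorphically trivial. Any trivialization turns this section into the required function $g$.
\end{proof}

\begin{qt}\label{final}
Can one take $D=\emptyset$ in Theorem \ref{main}? By Proposition \ref{exhaustion} and Markoe's theorem on increasing unions \cite{M}, this is equivalent to $\HH^1(\tX,\OO)=0$. It does not follow from contractibility and meromorphic convexity alone: there are meromorphically convex increasing unions of copies of $\CC^2$ without non-constant holomorphic functions (\cite{BF}, \cite{BS}).

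One would have to bound the holomorphic hulls $\hat K_\Omega$ independently of $\Omega$. They all lie in one sublevel set, and Proposition \ref{curves} bounds the part swept out by curves with boundary in $K$. The linking argument does not detect an infinite tower of curves, each having its boundary close to a non-separating loop of the preceding one, and we have not been able to exclude such a tower.
\end{qt}

\end{document}
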